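\documentclass{amsart}
\usepackage{amssymb, amsthm, enumerate, mathtools}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{assumption}[definition]{Assumption}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Af}{\mathbf{A}_{\mathrm{f}}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Fb}{\overline{\FF}_\ell}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Zh}{\widehat{\ZZ}}
\newcommand{\Kh}{\widehat{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1 & #2 \\ #3 & #4\end{smallmatrix}\right)}
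\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Non-vanishing of anticyclotomic $L$-values, uniformly in the weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We show that only finitely many self-dual Gr\"ossencharacters of an imaginary quadratic field, of arbitrary weight and unramified outside a fixed finite set, have root number $+1$ and vanishing central value. We also give a non-vanishing theorem for anticyclotomic twists which holds for all newforms of a given level at once.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The main result}

Let $K$ be an imaginary quadratic field, and $\chi$ a Gr\"ossencharacter of $K$ of \emph{weight} $w \ge 1$, so that $\chi((\alpha)) = \alpha^w$ for $\alpha$ congruent to $1$ modulo the conductor. We call $\chi$ \emph{self-dual} if its theta series has trivial Nebentypus. The function $L(\chi, s)$ then has a functional equation with centre $s = \frac{w+1}{2}$ and sign $W(\chi) = \pm 1$. We study the central value when the weight and the conductor both vary.

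\begin{theorem*}[Theorem \ref{thm:hecke}]
 Let $S$ be a finite set of primes. There are only finitely many self-dual Gr\"ossencharacters $\chi$ of $K$, of all weights together, such that
 \begin{itemize}
  \item $\chi$ is unramified outside $S$;
  \item $W(\chi) = +1$;
  \item $L(\chi, \frac{w+1}{2}) = 0$.
 \end{itemize}
\end{theorem*}

The primes of $S$ may be split, inert or ramified, and $2$ is allowed. It follows that all but finitely many CM newforms with trivial character, sign $+1$ and level supported on $S$ have finite Bloch--Kato Selmer groups (Corollary \ref{cor:selmer}).

The same method applies to twists of a newform $f$, and there the weight of $f$ can vary too. Call $\chi$ \emph{anticyclotomic} if it is trivial on $\Zh^\times$ when viewed as a character of the finite id\`eles.

\begin{theorem*}[Theorem \ref{thm:rankin}]
 Let $S$ be a finite set of primes, and $N \ge 1$ an integer whose prime factors all split in $K$. There is a constant $C(K, N, S)$ with the following property. For every newform $f$ on $\Gamma_0(N)$, of any weight $k$, and every anticyclotomic $\chi$ of any weight $w \ge k$, unramified outside $S$ and with conductor of norm greater than $C(K,N,S)$, we have
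 \[ L\left(f/K, \chi, \tfrac{k+w}{2}\right) \ne 0. \]
\end{theorem*}

Here $w \ge k$ is exactly the condition for the sign to be $+1$. We prove nothing about derivatives when the sign is $-1$, and neither theorem is effective.

\subsection{Relation to earlier work}

Two cases of the first theorem are classical. Greenberg \cite{Gr} proved it for characters of bounded conductor and arbitrary weight. Rohrlich \cite{Ro} proved it for $w = 1$ and arbitrary conductor supported on $S$, and Jia \cite{Ji} recently removed his hypothesis on the class number. (The two results are recalled side by side in \cite[\S 5.2]{FW}.) As far as we know, their common generalization has remained open. We use Greenberg's theorem as an input, so our task is to treat all weights at once when the conductor is large.

To do this we reduce modulo an auxiliary split prime $\ell$, after which the weight matters only modulo $\ell - 1$. We then follow the strategy of Hida \cite{Hi}, which adapts an argument of Sinnott \cite{Si}. A trace along Frobenius turns the vanishing of an $L$-value into a linear relation of bounded length between values of a modular form at CM points, and a Zariski density theorem rules out the relation.

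We need three things beyond this scheme. The first is a density theorem for an arbitrary sequence of conductors, growing at several primes at unrelated rates (Theorem \ref{thm:density}). We prove it by the Hecke correspondence argument of Edixhoven \cite{Ed}, which was carried over to positive characteristic by Edixhoven and Richard \cite{ER}. The second is a way of passing from $W(\chi) = +1$ to a non-zero Fourier coefficient without local hypotheses (\S \ref{sect:signs}). This is a form of the epsilon dichotomy of \cite{HKS}, which Hsieh \cite{Hs1} brought into the subject. The third, for the second theorem, is the finiteness of the set of eigenforms modulo $\ell$ of a given level.

\subsection{Relations to other work}

Non-vanishing modulo $\ell$ of Hecke $L$-values in anticyclotomic towers has been studied by Hida \cite{Hi}, Finis \cite{Fi}, Hsieh \cite{Hs1}, He \cite{He}, and Burungale, He, Kobayashi and Ota \cite{BHKO}. The result closest to our second theorem is Hsieh's \cite[Theorem C]{Hs2}. These works fix the infinity-type (and the form $f$) and let the conductor grow at a single prime. They give information on $\ell$-adic valuations which we do not seek. See \cite{He} for the distinction between ``infinitely many'' and ``all but finitely many'' twists in the results based on Hida's density theorem. In the cyclotomic setting, the passage from one prime to several is due to Friedman \cite{Fr}.

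Mazur's conjecture on twists of a fixed weight $2$ form by ring class characters was proved by Vatsal and Cornut, using ergodic theory; see \cite{CV}. Those twists have $w = 0$, so they lie outside the range considered here.

\section{Modular forms and toric periods}

This section fixes our conventions and records one local formula, which will be used in both applications.

\subsection{Setup}

Fix $K \subset \CC$, of discriminant $D$. Write $\Af$ for the finite ad\`eles of $\QQ$, and put $\Kh = K \otimes \Af$, $K_q = K \otimes \QQ_q$ and $\cO_q = \cO_K \otimes \ZZ_q$. Let $\|\cdot\|$ be the norm on $\Af^\times$. Let $\eps = \prod_q \eps_q$ be the quadratic character of $\Af^\times / \QQ_{>0} \cong \Zh^\times$ whose kernel is the image of the norm $\mathrm{N}$ from $\Kh^\times$. Put $e(z) = \exp(2\pi i z)$, and let $\psi$ be the character of $\Af / \Zh = \QQ/\ZZ$ induced by $e$. Haar measures give $\ZZ_q$, $\cO_q$ and their unit groups volume $1$.

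A Gr\"ossencharacter of weight $w$ is a continuous character $\chi$ of $\Kh^\times$ with $\chi(\alpha) = \alpha^w$ for $\alpha \in K^\times$. It is self-dual if $\chi = \eps$ on $\Zh^\times$, in which case $w$ is odd. It is anticyclotomic if $\chi = 1$ on $\Zh^\times$, in which case $w$ is even. We write $n_q(\chi)$ for the least $n \ge 0$ such that $\chi$ is trivial on $(1 + q^n \cO_q) \cap \cO_q^\times$.

\subsection{Definitions: modular forms}

Consider pairs $(V, \eta)$, where $V \subset \CC$ is the $\QQ$-span of a lattice and $\eta : \Af^2 \to V \otimes \Af$ is an isomorphism. Such a pair gives a lattice $\Lambda = V \cap \eta(\Zh^2)$, and hence an elliptic curve $\CC/\Lambda$ with the differential $dz$ and a full level $M$ structure for every $M$. We regard modular forms of weight $k$ and full level $M$ as functions of $(V, \eta)$, with $F(\lambda V, \lambda \eta) = \lambda^{-k} F(V, \eta)$. The group $\GL_2(\Af)$ acts by $(gF)(V, \eta) = F(V, \eta g)$.

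Let $\det \eta \in \Af^\times/\QQ_{>0}$ be the determinant of $\eta$ in any $\QQ$-basis $(\omega_1, \omega_2)$ of $V$ with $\operatorname{Im}(\omega_2/\omega_1) > 0$. Its image in $(\ZZ/M\ZZ)^\times$ determines the Weil pairing of the level structure, so it indexes the geometric components of the modular curve.

For $\tau$ in the upper half-plane, let $(V_\tau, \eta_\tau)$ be the pair given by the basis $(2\pi i, 2\pi i \tau)$. Put $u(x) = \stbt 1x01$ and $d(y) = \stbt 100y$. A holomorphic form $F$ has Fourier expansions
\begin{equation}
 \label{eq:fourier}
 F(V_\tau, \eta_\tau d(y)) = c_0(y) + \sum_{s \in \QQ_{>0}} c_F(s/y)\, e(s\tau) \qquad (y \in \Zh^\times),
\end{equation}
which define a function $c_F$ on $\Af^\times$. The expansion indexed by $y$ lives on the component indexed by $y$. For $x \in \Af$ and $y \in \Af^\times$ we have
\begin{equation}
 \label{eq:borel}
 c_{u(x)F}(b) = \psi(bx)\, c_F(b), \qquad c_{d(y)F}(b) = c_F(b/y).
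\end{equation}

Let $\delta$ be the Maass--Shimura operator, which raises the weight by $2$. On the pairs $(V_\tau, \eta_\tau g)$ with $g \in \GL_2(\Zh)$ it is given in weight $k$ by $\frac{1}{2\pi i}\left(\frac{\partial}{\partial \tau} + \frac{k}{\tau - \bar\tau}\right)$. It satisfies $g(\delta F) = \|\det g\|\, \delta(gF)$ for all $g \in \GL_2(\Af)$.

\subsection{Definitions: periods}

Let $F$ be holomorphic of weight $k$, let $\chi$ have weight $k + 2j$ with $j \ge 0$, and let $\eta : \Af^2 \to \Kh$ be an isomorphism.

\begin{definition}
 For $t \in \Kh^\times$ we put
 \[ \chi^\circ(t) = \chi(t) \|\mathrm{N}t\|^j, \qquad I(t) = \chi(t) \cdot (\delta^j F)(K, t\eta). \]
 The function $I$ is locally constant on the compact group $K^\times \backslash \Kh^\times$. We write $P(F, \chi, \eta)$ for its integral.
\end{definition}

The commutation rule for $\delta$ shows that
\begin{equation}
 \label{eq:eigen}
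 (\eta^{-1} t_0 \eta) F = \chi^\circ(t_0)^{-1} F \quad \Longrightarrow \quad I(t t_0) = I(t) \text{ for all } t.
\end{equation}

\subsection{A local inversion formula}
\label{sect:inversion}

The following construction comes from \cite[\S 3]{JL}. Let $\mu_1, \mu_2$ be characters of $\QQ_q^\times$ with $|\mu_2(q)| \le |\mu_1(q)|$. For a Schwartz function $\Phi$ on $\QQ_q^2$, put $\widetilde\Phi(r, y) = \int \Phi(x, y) \psi(rx)\, dx$, and define
\[
 c_\Phi(b) = \int_{\QQ_q^\times} \widetilde\Phi(r, b/r)\, \mu_1(r) \mu_2(b/r)\, d^\times r, \qquad
 h_\Phi(v) = \int_{\QQ_q^\times} \Phi(yv)\, \frac{\mu_2}{\mu_1}(y)\, |y|\, d^\times y.
\]
The function $c_\Phi$ is locally constant on $\QQ_q^\times$ and vanishes for $|b|$ large. Replacing $\Phi$ by $\Phi \circ u(x)^{-1}$ multiplies it by $\psi(bx)$.

\begin{lemma}
 \label{lemma:inversion}
 For $x \in \QQ_q$ we have $\int c_\Phi(b)\, \mu_1(b)^{-1} \psi(-bx)\, db = h_\Phi(x, 1)$.
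\end{lemma}

\begin{proof}
 Substituting $b = ry$ turns the left-hand side into the absolutely convergent integral
 \[ \iint \widetilde\Phi(r, y)\, \psi(-ryx)\, \frac{\mu_2}{\mu_1}(y)\, |y|\, dr\, d^\times y. \]
 Now apply Fourier inversion in $r$.
\end{proof}

\section{CM points modulo $\ell$}

We now introduce CM points whose conductor grows at several primes, and show that suitable tuples of their reductions are Zariski dense.

\subsection{Definitions}

Let $S$ be a finite set of primes containing those dividing $D$, with a partition $S = S_0 \sqcup S_1$ in which $S_1 \ne \varnothing$. For each $q$ write $\cO_q = \ZZ_q \vartheta_q + \ZZ_q$, taking $\vartheta_q$ to be a uniformizer if $q$ is ramified.

For a tuple $\bn = (n_p)_{p \in S_1}$ of positive integers, define $\eta_{\bn} : \Af^2 \to \Kh$ as follows.
\begin{itemize}
 \item At $p \in S_1$ it is given by the basis $(p^{n_p} \vartheta_p, 1)$.
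 \item At a non-split $q \notin S_1$ it is given by the basis $(\vartheta_q, 1)$.
 \item At a split $q \notin S_1$ it is a fixed isomorphism of algebras $\QQ_q^2 \cong K_q$.
\end{itemize}
The corresponding lattice is the order of conductor $\prod p^{n_p}$. A direct calculation shows that, for $p \in S_1$ and $x$ in a bounded subset of $\QQ_p$,
\begin{equation}
 \label{eq:unipotent}
 \eta_{\bn}^{-1} (1 + p^{n_p} x \vartheta_p)\, \eta_{\bn} = u(x) \kappa, \quad \text{where $\kappa \to 1$ uniformly as $n_p \to \infty$.}
\end{equation}

\begin{definition}
 Let $\cT \subset \Kh^\times$ be the subgroup generated by $\Af^\times$, by $\prod_{q \notin S_1} \cO_q^\times$, and by the $\vartheta_q$ for ramified $q \in S_0$. Let $\Gamma = \Kh^\times / K^\times \cT$, and let $\Delta$ be the torsion subgroup of $\Gamma$.
\end{definition}

The map $\prod_{p \in S_1} \cO_p^\times / \ZZ_p^\times \to \Gamma$ has finite kernel and cokernel. So $\Delta$ is finite, and we can write $\Gamma = \Delta \times \Gamma_0$ with $\Gamma_0 \cong \prod_{p \in S_1} \ZZ_p$. For large $r$, the group $(1 + p^r \cO_p)/(1 + p^r \ZZ_p)$ maps isomorphically onto an open subgroup $\Gamma_p(r)$ of the $p$-part of $\Gamma_0$.

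\begin{lemma}
 \label{lemma:torsion}
 An element of $\Delta$ which is represented by an id\`ele $t$ with $t_p \in \QQ_p^\times$ for all $p \in S_1$ is trivial.
\end{lemma}

\begin{proof}
 We have $t^a \in \alpha \cT$ for some $a \ge 1$ and $\alpha \in K^\times$. Looking at one prime of $S_1$ shows that $\alpha \in \QQ$, so $t^a \in \cT$. Hence the two valuations of $t$ above each split prime are equal. Since $K_q^\times \subset \cT$ for every non-split $q \notin S_1$, it follows that $t \in \cT$.
\end{proof}

\subsection{Reduction}

Let $\ell \ge 5$ be a prime which is split in $K$ and not in $S$. Let $R \subset \overline{\QQ} \subset \CC$ be a valuation ring above $\ell$, with maximal ideal $\fm$ and residue field $\Fb$. Let $M$ be a multiple of $D$ with all its prime factors in $S$.

Let $\Ig_M$ be the Igusa curve over $\FF_\ell$. It classifies elliptic curves with a full level $M$ structure and a differential of Hasse invariant $1$. By Igusa's irreducibility theorem \cite[Chapter 12]{KM}, its geometric components are again indexed by $(\ZZ/M\ZZ)^\times$.

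Choose $\Omega \in \CC^\times$ such that $(\CC/\Omega\cO_K, dz)$ has a model $(A, \omega)$ over $R$ whose reduction $(\bar A, \bar\omega)$ has Hasse invariant $1$. This is possible because the reduction is ordinary. Let $T \subset \Kh^\times$ be the group of id\`eles with trivial component at $\ell$; it surjects onto $\Gamma$. For $t \in T$, the curve attached to $(\Omega K, \Omega t \eta_{\bn})$ is related to $A$ by a prime-to-$\ell$ quasi-isogeny preserving $dz$. Its reduction is therefore a point
\[ x_{\bn}(t) \in \Ig_M(\Fb), \]
lying on the component indexed by $\mathrm{N}(t) \det \eta_{\bn}$. These curves have conductor prime to $\ell$, so they are the canonical lifts of their reductions. In particular, reduction is bijective on homomorphisms between them.

The next statement combines the $q$-expansion principle with Katz's comparison of the complex and $\ell$-adic differential operators at CM points.

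\begin{theorem}[{Katz, \cite[\S 1.6]{Ka1}, \cite[Chapter VIII]{Ka2}, \cite[\S\S 2.4--2.6]{Ka3}}]
 \label{thm:katz}
 Let $F$ be holomorphic of weight $k$ and level $M$, with all coefficients of the expansions \eqref{eq:fourier} in $R$, and let $j \ge 0$. There is a unique regular function $\theta^j \bar F$ on $\Ig_M \otimes \Fb$ whose expansions are obtained from \eqref{eq:fourier} by applying $\left(\frac{1}{2\pi i}\frac{d}{d\tau}\right)^j$ and reducing modulo $\fm$. For $t \in T$, the number $\Omega^{-k-2j} (\delta^j F)(K, t\eta_{\bn})$ lies in $R$ and reduces to $(\theta^j \bar F)(x_{\bn}(t))$.
\end{theorem}

\begin{lemma}
 \label{lemma:frobenius}
 Suppose that $(\bar A, \bar\omega)$ is defined over $\FF_Q$. There is $\varphi \in T$ such that the $Q$-power Frobenius sends $x_{\bn}(t)$ to $x_{\bn}(\varphi t)$, for all $\bn$ and $t$.
\end{lemma}

\begin{proof}
 The point $x_{\bn}(t)$ is determined by $(\bar A, \bar\omega)$ and the basis $t\eta_{\bn}$ of the prime-to-$\ell$ rational Tate module of $\bar A$. Frobenius acts on this module as the Frobenius endomorphism, which is an element of $\cO_K$. Take $\varphi$ to be the prime-to-$\ell$ part of this element.
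\end{proof}

\subsection{Zariski density}

Let $(\bn_i)_{i \ge 1}$ be a sequence of tuples, each coordinate of which tends to infinity. Let $\gamma_1 = 1, \gamma_2, \dots, \gamma_r \in T$ represent the elements of $\Delta$.

\begin{theorem}
 \label{thm:density}
 Let $y \in \Zh^\times$ satisfy $\eps(y) = \eps(\det \eta_{\bn_i})$ for all $i$, and let $C$ be the component of $\Ig_M \otimes \Fb$ indexed by $y$. Then the Zariski closure of
 \[ \Xi = \left\{ \big(x_{\bn_i}(t\gamma_1), \dots, x_{\bn_i}(t\gamma_r)\big) : i \ge 1,\ t \in T,\ x_{\bn_i}(t) \in C \right\} \]
 contains a connected component of $C \times \Ig_M^{r-1}$.
\end{theorem}

The geometric input is Theorem \ref{thm:heckestable}, whose proof is independent of the rest of the paper and is postponed to Appendix \ref{sect:appendix}.

\begin{proof}
 Let $Z \subseteq \mathbb{A}^r$ be the closure of the image of $\Xi$ under the $j$-invariants. As $j$ has finite fibres, it suffices to show that $Z = \mathbb{A}^r$.

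 By the hypothesis on $y$, each $i$ contributes a non-empty finite set of points. The conductor of their endomorphism rings tends to infinity with $i$. So $\dim Z > 0$. Moreover, every dense open subset of a component $Z_1$ of positive dimension contains points coming from infinitely many $i$. In particular, no coordinate is constant on $Z_1$.

 Suppose that the $a$-th and $b$-th elliptic curves over the generic point of $Z_1$ are geometrically isogenous, by an isogeny of degree $d$. This isogeny spreads out over a finite cover of a dense open subset. Specializing and lifting to characteristic $0$, we find for infinitely many $i$ an element $\alpha \in K^\times$ such that $\alpha \gamma_a \gamma_b^{-1}$ maps the order $\eta_{\bn_i}(\Zh^2)$ into itself with index $d$. This id\`ele generates an integral ideal of norm $d$, so there are only finitely many possible $\alpha$, and one of them occurs for infinitely many $i$. For this $\alpha$ and each $p \in S_1$, the $p$-component of $\alpha \gamma_a \gamma_b^{-1}$ lies in $\ZZ_p + p^n \cO_p$ for all $n$, hence in $\ZZ_p$. Lemma \ref{lemma:torsion} gives $a = b$.

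 Finally, let $q \ne \ell$ be a prime congruent to $1$ modulo $M$. It splits in $K$. Multiplying $t$ by a uniformizer at one prime above $q$ preserves the condition $x_{\bn_i}(t) \in C$, and changes each coordinate by an isogeny of degree $q$. Hence $Z \subseteq T_q Z$, in the notation of the appendix. All the hypotheses of Theorem \ref{thm:heckestable} hold, so $Z = \mathbb{A}^r$.
\end{proof}

\section{Non-vanishing of periods}

Both of our theorems will be proved by contradiction, starting from a sequence of vanishing $L$-values. In this section we isolate the properties of such a sequence which are incompatible with the vanishing of the periods.

\subsection{Sequences of characters}

\begin{definition}
 A sequence $(\chi_i)$ of Gr\"ossencharacters unramified outside $S$ is \emph{adapted} to $(S_0, S_1)$ if the following hold.
 \begin{enumerate}[(a)]
  \item The restrictions of $\chi_i$ to $\Zh^\times$, and to $\cO_q^\times$ for $q \in S_0$, are independent of $i$.
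  \item For $p \in S_1$, the integers $n_{i,p} = n_p(\chi_i)$ tend to infinity.
  \item For $p \in S_1$ there is $\xi_p \in \ZZ_p^\times$ such that, for each $m$ and all $i$ large in terms of $m$,
  \[ \chi_i(1 + p^{n_{i,p}} x \vartheta_p) = \psi(-\xi_p x) \qquad (x \in p^{-m}\ZZ_p). \]
 \end{enumerate}
 We then write $\bn_i = (n_{i,p})_{p \in S_1}$ and $\eta_i = \eta_{\bn_i}$.
\end{definition}

\begin{lemma}
 \label{lemma:adapted}
 Let $(\chi_i)$ be unramified outside $S$, with unbounded conductors and a fixed restriction to $\Zh^\times$. Then some subsequence is adapted to some partition with $S_1 \ne \varnothing$.
\end{lemma}

\begin{proof}
 Pass to a subsequence along which each $n_q(\chi_i)$ is constant or tends to infinity. This defines the partition, and a further subsequence satisfies (a) and (b). For $n = n_{i,p}$ large, the function $x \mapsto \chi_i(1 + p^n x \vartheta_p)$ is a character of $p^{-\lfloor n/2 \rfloor}\ZZ_p / \ZZ_p$. It is non-trivial on $p^{-1}\ZZ_p$, because $\chi_i$ is trivial on $1 + p^{n-1}\ZZ_p$ but not on $1 + p^{n-1}\cO_p$. So it equals $\psi(-\xi_{i,p} x)$ for a unit $\xi_{i,p}$. Choose a subsequence along which these units converge.
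\end{proof}

\subsection{The criterion}

\begin{assumption}
 \label{assump:main}
 The sequence $(\chi_i)$ is adapted to $(S_0, S_1)$. The $F_i$ are holomorphic forms of level $M$ and weight $k_i$, and $\chi_i$ has weight $w_i = k_i + 2j_i$ with $j_i \ge 0$. Moreover:
 \begin{enumerate}[(i)]
  \item We have $(\eta_i^{-1} t \eta_i) F_i = \chi_i^\circ(t)^{-1} F_i$ for all $t \in \cT$.
  \item The expansions of $F_i$ have coefficients in $R$, and their reductions modulo $\fm$ are independent of $i$.
  \item There is $b \in \Af^\times$, with $b_\ell \in \ZZ_\ell^\times$ and $b_p = \xi_p$ for $p \in S_1$, such that for all $i$ we have $c_{F_i}(b) \in R^\times$ and $\eps(b) = \eps(\det \eta_i)$.
 \end{enumerate}
\end{assumption}

\begin{theorem}
 \label{thm:criterion}
 Under Assumption \ref{assump:main}, we have $P(F_i, \chi_i, \eta_i) \ne 0$ for all large $i$.
\end{theorem}

\begin{proof}
 If not, we may pass to a subsequence and suppose that all the periods vanish. By (ii), the function $\theta^{j_i} \bar F_i$ depends only on $j_i \bmod (\ell - 1)$ and on whether $j_i = 0$. We may suppose that these data are constant, and we call the function $\mathcal{F}$.

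 A power of any $t \in T$ is the product of an element of $K^\times$ prime to $\ell$ and a unit id\`ele. So $\chi_i(T) \subset R^\times$, and $\chi_i$ reduces to a character $\bar\chi_i : T \to \Fb^\times$. By Theorem \ref{thm:katz}, $\Omega^{-w_i}$ times the integrand $I_i$ is $R$-valued, with reduction
 \[ \bar I_i(t) = \bar\chi_i(t)\, \mathcal{F}(x_{\bn_i}(t)). \]
 By (i) and \eqref{eq:eigen}, these functions factor through $\Gamma$. Give $\Gamma_0$ volume $1$. Since $\ell \notin S_1$, integration of locally constant functions commutes with reduction modulo $\fm$. Thus $\int_\Gamma \bar I_i = 0$.

 \emph{Step 1: choice of a finite field.} Suppose $t \in T$ maps into $\Delta$. Then $t^{2|\Delta|} = \alpha v$, with $\alpha \in K^\times$ prime to $\ell$ and $v \in \Zh^\times \prod_{q \notin S_1} \cO_q^\times$. As $\ell$ is split, $\alpha^{w_i}$ reduces into $\FF_\ell^\times$; and $\chi_i(v)$ has bounded order. So the order of $\bar\chi_i(t)$ is bounded independently of $i$ and $t$. We can therefore fix a power $Q$ of $\ell$ such that
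 \begin{itemize}
  \item $\mathcal{F}$ and $(\bar A, \bar\omega)$ are defined over $\FF_Q$;
  \item $Q \equiv 1$ modulo $4\prod_{p \in S_1} p$;
  \item every $\rho_i \coloneqq \bar\chi_i^{\,Q-1}$ factors through $\Gamma/\Delta$.
 \end{itemize}
 We may also suppose that the values $\lambda_a = \bar\chi_i(\gamma_a)$ do not depend on $i$. Put $m_p = v_p(Q - 1)$ for $p \in S_1$.

 \emph{Step 2: conjugation by Frobenius.} By Lemma \ref{lemma:frobenius}, for $\nu \ge 0$ we have
 \[ \bar I_i(t)^{Q^\nu} = \bar\chi_i(\varphi)^{-\nu Q^\nu} \cdot \bar\chi_i(\varphi^\nu t)^{Q^\nu - 1}\, \bar I_i(\varphi^\nu t). \]
 Raising the equation $\int_\Gamma \bar I_i = 0$ to the power $Q^\nu$ therefore gives
 \[ \int_\Gamma \rho_i^{(Q^\nu - 1)/(Q - 1)}\, \bar I_i = 0. \]
 The integer $Q$ topologically generates $\prod_{p \in S_1}(1 + p^{m_p}\ZZ_p)$, so these exponents are dense in $\prod_{p \in S_1} \ZZ_p$. Hence $\int_\Gamma \rho_i^a \bar I_i = 0$ for every $a \in \ZZ$. By orthogonality, the integral of $\bar I_i$ over each coset of $\ker \rho_i$ is zero.

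 For fixed $m$ and large $i$, the character $\bar\chi_i$ has exact order $p^m$ on $1 + p^{n_{i,p} - m}\cO_p$. Taking $m = m_p$ and $m = m_p + 1$, we see that for large $i$
 \[ \ker \rho_i = \Delta \times \prod_{p \in S_1} \Gamma_p(n_{i,p} - m_p). \]

 \emph{Step 3: the integral over the second factor.} The map $x \mapsto 1 + p^{n_{i,p}} x \vartheta_p$ identifies $p^{-m_p}\ZZ_p$ with $\Gamma_p(n_{i,p} - m_p)$, and respects the invariant probability measures. Let $F_i'$ be the average of $\psi(-\xi x)\, u(x) F_i$ over $x \in \prod_{p \in S_1} p^{-m_p}\ZZ_p$, where $\xi = (\xi_p)$. By \eqref{eq:unipotent}, for large $i$ the average of $I_i$ over $t \prod_p \Gamma_p(n_{i,p} - m_p)$ is
 \[ \chi_i(t) \cdot (\delta^{j_i} F_i')(K, t\eta_i). \]
 The forms $F_i'$ have level $M' = M \prod p^{2m_p}$. By \eqref{eq:borel}, their expansions are obtained from those of $F_i$ by keeping only the terms whose index lies in $\xi_p + p^{m_p}\ZZ_p$ at every $p \in S_1$. So $\theta^{j_i} \bar F_i'$ is a function $\mathcal{F}'$ on $\Ig_{M'} \otimes \Fb$ independent of $i$. The conclusion of Step 2 now reads
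 \begin{equation}
  \label{eq:relation}
  \sum_{a=1}^r \lambda_a\, \mathcal{F}'(x_{\bn_i}(t\gamma_a)) = 0 \qquad \text{for all $t \in T$ and all large $i$.}
 \end{equation}

 \emph{Step 4: conclusion.} Write the element $b$ of (iii) as $s/y$, with $s \in \QQ_{>0}$ and $y \in \Zh^\times$. Let $C$ be the component of $\Ig_{M'} \otimes \Fb$ indexed by $y$. By \eqref{eq:relation} and Theorem \ref{thm:density}, the function $\sum_a \lambda_a \mathcal{F}'(z_a)$ vanishes on a whole component of $C \times \Ig_{M'}^{r-1}$. Varying $z_1$ alone shows that $\mathcal{F}'$ is constant on $C$. But the coefficient of $e(s\tau)$ in its expansion on $C$ is the reduction of $s^{j_i} c_{F_i}(b)$, which is non-zero because $s$ is prime to $\ell$. This is a contradiction.
\end{proof}

\section{Hecke $L$-values}

We apply Theorem \ref{thm:criterion} to a single Eisenstein series of weight $1$. Throughout this section $\chi$ is self-dual of weight $w = 1 + 2j$, and unramified outside $S$. Thus $\chi^\circ = \eps \|\cdot\|^{-1}$ on $\Af^\times$. In \S \ref{sect:inversion} we take $\mu_1 = \eps_q$ and $\mu_2 = 1$.

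\subsection{Eisenstein series}

Let $\Phi = \bigotimes \Phi_q$ be a Schwartz function on $\Af^2$ with $\Phi(zv) = \eps(z)\Phi(v)$ for $z \in \Zh^\times$, and with $\Phi_q$ the characteristic function of $\ZZ_q^2$ for $q \notin S$. Hecke's series
\[ E_\Phi(V, \eta) = \sum_{0 \ne \lambda \in V} \Phi(\eta^{-1}\lambda)\, \lambda^{-1} |\lambda|^{-2s} \Big|_{s=0}, \]
defined by analytic continuation, is a holomorphic form of weight $1$, and $gE_\Phi = E_{\Phi \circ g^{-1}}$. By the Lipschitz summation formula, the coefficient of $e(s\tau)$ in its expansion indexed by $y$ is $-2\sum_{r \in \QQ_{>0}} \widetilde\Phi(r, s/(ry))$. Since $\Af^\times = \QQ_{>0} \times \Zh^\times$, this gives
\begin{equation}
 \label{eq:eiscoeff}
 c_{E_\Phi}(b) = -2 \prod_q c_{\Phi_q}(b_q).
\end{equation}
If $\Phi$ takes algebraic values, then all the coefficients, including the constant terms, are algebraic with bounded denominators.

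For a Schwartz function $\Psi$ on $K_q$, put
\[ Z_q(\Psi) = \int_{K_q^\times} \Psi(x)\, \chi^\circ(x)^{-1}\, d^\times x. \]
We have $(\chi^\circ)^{-1} = \chi^u \|\mathrm{N}(\cdot)\|^{1/2}$ with $\chi^u$ unitary. So this is Tate's local integral at the central point, and it converges absolutely.

\begin{proposition}
 \label{prop:unfold}
 If $L(\chi, \frac{w+1}{2}) = 0$, then $P(E_\Phi, \chi, \eta_{\bn}) = 0$ for all $\bn$.
\end{proposition}

\begin{proof}
 Put $\Psi = \Phi \circ \eta_{\bn}^{-1}$. Differentiating term by term shows that $I(t)$ is a constant multiple of the value at $s = 0$ of
 \[ \sum_{\lambda \in K^\times} \Psi(t^{-1}\lambda)\, \chi^\circ(t^{-1}\lambda)^{-1}\, \|\mathrm{N}(t^{-1}\lambda)\|^s; \]
 note that $\chi^\circ(\lambda)^{-1} = \bar\lambda^j \lambda^{-j-1}$. The integral over $t$ unfolds to a Tate integral over $\Kh^\times$. Its value at $s = 0$ is a constant multiple of $L^S(\bar\chi, j+1) \prod_{q \in S} Z_q(\Psi_q)$, where $\bar\chi$ here denotes the complex conjugate and $L^S$ omits the Euler factors above $S$. Self-duality gives $L(\bar\chi, s) = L(\chi, s)$, so this is zero.
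\end{proof}

\subsection{Local signs}
\label{sect:signs}

Let $\langle Y, X \rangle = \Tr(\bar Y X / \sqrt{D})$, where $\operatorname{Im}\sqrt{D} > 0$. This is the determinant pairing for an oriented $\ZZ$-basis of $\cO_K$. For a Schwartz function $\Psi$ on $K_q$, put
\[ \Psi^\sharp(X) = \int_{K_q} \Psi(Y)\, \psi(\langle Y, X \rangle)\, dY. \]

\begin{lemma}
 \label{lemma:signs}
 There are signs $s_q(\chi) = \pm 1$, depending only on $\chi^\circ|_{K_q^\times}$ and equal to $1$ for $q \notin S$, such that $Z_q(\Psi^\sharp) = s_q(\chi) Z_q(\Psi)$ for all $\Psi$. Their product is $W(\chi)$.
\end{lemma}

\begin{proof}
 The function $\Psi^\sharp$ is the Fourier transform of $\Psi$ for the character $\psi(\Tr(-x/\sqrt{D}))$, composed with complex conjugation. We have $\chi^u(\bar x) = \chi^u(x)^{-1}$. So the identity is Tate's local functional equation at the centre, with $s_q(\chi)$ the product of the local root numbers of $\chi^u$ above $q$. It is a sign because $\sharp$ is an involution. It is $1$ for $q \notin S$ because the characteristic function of $\cO_q$ is fixed by $\sharp$.

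 It remains to see that the archimedean root number is $1$. At infinity, $\psi$ extends by $e(-x)$ and $\chi^u$ by $(z/|z|)^w$. Rescale so that $\langle Y, X \rangle = \operatorname{Im}(\bar Y X)$. The claim then follows from
 \[ \int_{\CC} \bar Y^w e^{-\pi |Y|^2} e\big(-\operatorname{Im}(\bar Y X)\big)\, dY = \bar X^w e^{-\pi |X|^2}. \]
 To obtain this, differentiate $\int_\CC e^{-\pi|Y|^2 + \pi a Y + \pi b \bar Y} dY = e^{\pi ab}$ a total of $w$ times in $b$, and put $(a, b) = (\bar X, -X)$.
\end{proof}

\begin{lemma}
 \label{lemma:dichotomy}
 Let $\eta_q : \QQ_q^2 \to K_q$ be an isomorphism, with determinant $d_q$ for the pairing $\langle\,,\rangle$. If $Z_q(\Phi \circ \eta_q^{-1}) \ne 0$, then there is $b \in \QQ_q^\times$ with
 \[ c_\Phi(b) \ne 0 \quad\text{and}\quad \eps_q(b) = \eps_q(d_q)\, s_q(\chi). \]
\end{lemma}

\begin{proof}
 Write $\sigma = \eps_q(d_q) s_q(\chi)$ and $\mathcal{Z}(\Phi) = Z_q(\Phi \circ \eta_q^{-1})$. Define $\Phi^*$ by $\widetilde{\Phi^*}(r, y) = \widetilde\Phi(y, r)$, so that $c_{\Phi^*} = \eps_q \cdot c_\Phi$. By Fourier inversion, $\Phi^*(X) = \int \Phi(Y) \psi(\det(Y, X))\, dY$. In other words,
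 \[ \Phi^*(\eta_q^{-1} X) = |d_q|^{-1} (\Phi \circ \eta_q^{-1})^\sharp(X/d_q). \]
 Since $\chi^\circ(d_q)^{-1} = \eps_q(d_q)|d_q|$, Lemma \ref{lemma:signs} gives $\mathcal{Z}(\Phi^*) = \sigma \mathcal{Z}(\Phi)$. So $\Phi' = \Phi + \sigma\Phi^*$ satisfies $\mathcal{Z}(\Phi') = 2\mathcal{Z}(\Phi) \ne 0$.

 Now $\mathcal{Z}(\Phi')$ is the integral of $\chi^\circ(x)^{-1} h_{\Phi'}(\eta_q^{-1}x)$ over $K_q^\times/\QQ_q^\times$. Hence $h_{\Phi'}(x, 1) \ne 0$ for some $x$. By Lemma \ref{lemma:inversion}, the function $c_{\Phi'} = (1 + \sigma\eps_q)\, c_\Phi$ is not identically zero, which is the assertion.
\end{proof}

\subsection{The finiteness theorem}

\begin{theorem}[Greenberg, \cite{Gr}]
 \label{thm:greenberg}
 For each $B$, only finitely many self-dual Gr\"ossencharacters of $K$ with conductor of norm at most $B$ have root number $+1$ and vanishing central value.
\end{theorem}

\begin{theorem}
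 \label{thm:hecke}
 For each finite set $S$ of primes, only finitely many self-dual Gr\"ossencharacters of $K$ unramified outside $S$ have root number $+1$ and vanishing central value.
\end{theorem}

\begin{proof}
 Enlarge $S$ to contain the primes dividing $D$, and suppose that there are infinitely many such characters. By Theorem \ref{thm:greenberg} their conductors are unbounded. So by Lemma \ref{lemma:adapted} they contain a sequence $(\chi_i)$ adapted to some $(S_0, S_1)$. For ramified $q \in S_0$ the square of $\chi_i^\circ(\vartheta_q)$ is independent of $i$. We may therefore suppose that $\chi_i^\circ|_{K_q^\times}$ is independent of $i$ for every non-split $q \in S_0$.

 Define $\Phi_q$ for $q \in S$ as follows.
 \begin{itemize}
  \item For $q \in S_0$, let $\Phi_q \circ \eta_{i,q}^{-1}$ be the restriction of $\chi_i^\circ$ to $\cO_q^\times$ if $q$ is unramified, and to $\cO_q^\times \cup \vartheta_q \cO_q^\times$ if $q$ is ramified, extended by zero.
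  \item For $p \in S_1$, let $\Phi_p(x, y) = \eps_p(y)$ on $\ZZ_p \times \ZZ_p^\times$, and zero elsewhere.
 \end{itemize}
 These functions do not depend on $i$. We take $F_i = E_\Phi$ for all $i$, and check Assumption \ref{assump:main}.

 Condition (i) is clear for $t \in \Af^\times$ and for $t \in \cO_q^\times$ with $q \notin S_1$. For ramified $q \in S_0$, the element $\chi_i^\circ(\vartheta_q)\vartheta_q$ moves the support to $\vartheta_q\cO_q^\times \cup q\cO_q^\times$. The piece on $q\cO_q^\times$ gives the same Eisenstein series as the piece on $\cO_q^\times$, since the centre acts by $(\chi_i^\circ)^{-1}$. So (i) holds.

 For every $q \in S$, the function $\Phi_q \circ \eta_{i,q}^{-1}$ agrees with $\chi_i^\circ$ on its support, so its integral $Z_q$ is non-zero. Let $d_{i,q}$ be the determinant of $\eta_{i,q}$. For $q \in S_0$, Lemma \ref{lemma:dichotomy} gives $b_q$ with $c_{\Phi_q}(b_q) \ne 0$ and
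 \begin{equation}
  \label{eq:localsign}
  \eps_q(b_q) = \eps_q(d_{i,q})\, s_q(\chi_i).
 \end{equation}
 One choice of $b_q$ serves for all $i$. Indeed, if $q$ is non-split then nothing here depends on $i$, and if $q$ is split the lemma shows that both sides are always $1$.

 For $p \in S_1$ we take $b_p = \xi_p$. The function $c_{\Phi_p}$ equals $\eps_p$ on $\ZZ_p \smallsetminus \{0\}$, so $c_{\Phi_p}(b_p) \ne 0$. Fix $m$ such that $\eps_p$ is constant on $\xi_p + p^m\ZZ_p$. Let $\Phi_p'$ be the average of $\psi(-\xi_p x)\, \Phi_p \circ u(x)^{-1}$ over $x \in p^{-m}\ZZ_p$. Then $c_{\Phi_p'}$ is supported on $\xi_p + p^m\ZZ_p$. By \eqref{eq:unipotent} and the definition of $\xi_p$, for large $i$ we have
 \[ Z_p(\Phi_p' \circ \eta_{i,p}^{-1}) = Z_p(\Phi_p \circ \eta_{i,p}^{-1}) \ne 0. \]
 So Lemma \ref{lemma:dichotomy} shows that \eqref{eq:localsign} holds at $p$ as well.

 Put $b_q = 1$ for $q \notin S$. Multiplying the equations \eqref{eq:localsign}, we obtain
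 \[ \eps(b) = \eps(\det \eta_i)\, W(\chi_i) = \eps(\det \eta_i) \]
 for large $i$. Also $c_{E_\Phi}(b) \ne 0$, by \eqref{eq:eiscoeff}.

 Only now do we choose $\ell$. We take a split prime $\ell \notin S$, so large that the expansions of $E_\Phi$ are $\ell$-integral and $c_{E_\Phi}(b)$ is a unit at $\ell$. After discarding finitely many $i$, conditions (ii) and (iii) hold. Theorem \ref{thm:criterion} then contradicts Proposition \ref{prop:unfold}.
\end{proof}

\begin{corollary}
 \label{cor:selmer}
 Consider the CM newforms $g$, of any weight $k \ge 2$, with trivial character, sign $+1$, and level divisible only by primes in $S$. For all but finitely many of them, $L(g, k/2) \ne 0$, and the Bloch--Kato Selmer group of $g$ at the central twist is finite at every prime.
\end{corollary}

\begin{proof}
 Each such $g$ is the theta series of a self-dual Gr\"ossencharacter unramified outside $S$, of one of the finitely many imaginary quadratic fields unramified outside $S$. So the first assertion follows from Theorem \ref{thm:hecke}. Kato \cite[Theorem 14.2]{Kato} proved that $L(g, k/2) \ne 0$ implies the second.
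\end{proof}

\section{Rankin--Selberg $L$-values}

In this section the forms $F_i$ vary as well. Let $N$ be an integer whose prime factors split in $K$, and suppose that $S$ contains the primes dividing $ND$. We fix, once and for all, a split prime $\ell \ge 5$ dividing none of the integers $q(q+1)$ for $q \in S$.

\subsection{Local vectors}

Let $f = \sum a_n e(n\tau)$ be a newform of weight $k$ on $\Gamma_0(N)$, and let $\chi$ be anticyclotomic of weight $k + 2j$, with $j \ge 0$. We view $f$ as a function of pairs $(V, \eta)$. The centre acts on it by $\|\cdot\|^k = (\chi^\circ)^{-1}$. We have $c_f = \prod_q c_q$, where $c_q(b) = a_{q^n}$ if $v_q(b) = n \ge 0$, and $c_q(b) = 0$ if $b \notin \ZZ_q$.

\begin{proposition}
 \label{prop:vectors}
 There is a form $F$ in the span of the $\prod_{q \in S_0}\GL_2(\QQ_q)$-translates of $f$ with the following properties.
 \begin{enumerate}[(a)]
  \item We have $(\eta_{\bn}^{-1} t \eta_{\bn}) F = \chi^\circ(t)^{-1} F$ for $t \in \cT$. The level of $F$ is bounded in terms of $N$ and the $n_q(\chi)$ for $q \in S_0$.
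  \item We have $c_F = \prod_{q \in S_0} c_q' \prod_{q \notin S_0} c_q$, where each $c_q'$ is $R$-valued and non-zero modulo $\fm$.
  \item Given $a_q \bmod \fm$ and $\chi|_{\cO_q^\times}$, there are only finitely many possibilities for $c_q' \bmod \fm$.
 \end{enumerate}
\end{proposition}

\begin{proof}
 We modify $f$ at one prime $q \in S_0$ at a time.

 Suppose that $q$ is split, and identify $K_q$ with $\QQ_q^2$. By \eqref{eq:borel}, a linear combination of the operators $u(x)$ replaces $c_q$ by the function $c_q'$ equal to $\chi(1, b)$ on $\ZZ_q^\times$ and to zero elsewhere. The required properties at $q$ follow from \eqref{eq:borel}.

 Suppose that $q$ is not split, so that $q \nmid N$. Let $\alpha, \beta \in R^\times$ be the roots of $X^2 - a_q X + q^{k-1}$, ordered so that $|\beta| \le |\alpha|$. In \S \ref{sect:inversion}, take $\mu_1 = \alpha^{v_q}$ and $\mu_2 = \beta^{v_q}$. If $\Phi^0$ is the characteristic function of $\ZZ_q^2$, then $c_{\Phi^0} = c_q$. Translation by $g \in \GL_2(\QQ_q)$ replaces $c_q$ by $\beta^{-v_q(\det g)} c_{\Phi^0 \circ g^{-1}}$. For upper triangular $g$ this follows from \eqref{eq:borel} and the action of the centre, and the Iwasawa decomposition gives the general case.

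 The functions $\Phi^0 \circ g^{-1}$ span the Schwartz functions invariant under the scalars $\ZZ_q^\times$, and a cusp form is determined by its coefficients. So each such $\Phi$ gives a form $F_\Phi$ with local coefficient function $c_\Phi$, and
 \[ g F_\Phi = \beta^{-v_q(\det g)} F_{\Phi \circ g^{-1}}. \]

 Let $\Psi_1$ be the characteristic function of $\cO_q$ if $n_q(\chi) = 0$, and otherwise the restriction of $\chi$ to $\cO_q^\times$, extended by zero. Put $\Psi = \Psi_1$ if $q$ is inert, and
 \[ \Psi(x) = \Psi_1(x) + \chi^\circ(\vartheta_q)\, \beta^{-1}\, \Psi_1(x/\vartheta_q) \]
 if $q$ is ramified. Take $\Phi = \Psi \circ \eta_{\bn, q}$ and $c_q' = c_\Phi$. Property (a) at $q$ follows from the transformation rule for $F_\Phi$; in the ramified case we also use $\vartheta_q^2 \in q\cO_q^\times$. Each value of $c_\Phi$ is a finite sum of terms $\widetilde\Phi(q^n, bq^{-n})\, \alpha^n \beta^{v_q(b) - n}$, so it lies in $R$. The reductions of $q^k$, $\alpha$, $\beta$ and $\chi^\circ(\vartheta_q)$ range over finite sets, which gives (c).

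 It remains to see that $c_\Phi$ is non-zero modulo $\fm$. If $n_q(\chi) = 0$, then $c_\Phi(1) = 1$. Otherwise, note that the elements $1 + x\vartheta_q$, for $x \in \ZZ_q$, are units which generate $\cO_q^\times/\ZZ_q^\times$, and that $h_\Phi(x, 1) = \chi(1 + x\vartheta_q)$. By Lemma \ref{lemma:inversion},
 \[ \chi(1 + x\vartheta_q) - 1 = \int c_\Phi(b)\, \alpha^{-v_q(b)} \big(\psi(-bx) - 1\big)\, db. \]
 The integrand is compactly supported in $\QQ_q^\times$, so the right-hand side is a finite $R$-linear combination of values of $c_\Phi$. The left-hand side is a unit for some $x$, since $\chi|_{\cO_q^\times}$ is non-trivial and of order prime to $\ell$.
\end{proof}

\subsection{The uniform theorem}

\begin{theorem}
 \label{thm:rankin}
 There is a constant $C(K, N, S)$ such that $L(f/K, \chi, \frac{k+w}{2}) \ne 0$ whenever $f$ is a newform of weight $k$ on $\Gamma_0(N)$, and $\chi$ is anticyclotomic of weight $w \ge k$, unramified outside $S$, with conductor of norm greater than $C(K, N, S)$.
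\end{theorem}

\begin{proof}
 Otherwise there is a sequence of pairs $(f_i, \chi_i)$ with vanishing central values and unbounded conductors. By Lemma \ref{lemma:adapted} we may suppose that $(\chi_i)$ is adapted to some $(S_0, S_1)$, and that $\eps(\det \eta_i)$ is constant. Let $F_i$ be the form given by Proposition \ref{prop:vectors}.

 The number $P(F_i, \chi_i, \eta_i)$ is a toric period of a vector in the cuspidal representation generated by $f_i$. By Waldspurger's theorem \cite[Th\'eor\`eme 2]{Wa}, such a period can be non-zero only if the corresponding central value is non-zero. So all these periods vanish. We obtain a contradiction by checking Assumption \ref{assump:main} along a subsequence.

 Condition (i), and the existence of a common level $M$, come from Proposition \ref{prop:vectors}(a).

 For (ii), we use the fact that the newforms of level $N$, of all weights, have only finitely many reductions modulo $\fm$. For the eigenvalues $a_q$ with $q \nmid N\ell$ this is the theorem of Serre, Tate and Jochnowitz \cite{Jo}. For $q \mid N$ we have $a_q \in \{0, \pm q^{k/2 - 1}\}$. The reduction of $a_\ell$ is either zero or the Frobenius eigenvalue on an unramified constituent of the residual representation at $\ell$ \cite[Theorem 2]{Wi}. So we may suppose that $f_i \bmod \fm$ is constant, and then Proposition \ref{prop:vectors}(c) gives (ii) along a subsequence.

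 For (iii), put $b_p = \xi_p$ for $p \in S_1$, so that $c_p(b_p) = 1$. For $q \in S_0$ choose $b_q$ with $c_q'(b_q) \in R^\times$, and put $b_q = 1$ elsewhere. If $\eps(b)$ has the wrong sign, we correct it by putting $b_r = r$ at an inert prime $r \notin S$ with $a_r(f_i) \notin \fm$.

 Such a prime exists. If it did not, then by Chebotarev's theorem the residual Galois representation of $f_i$ would have trace zero on every element acting non-trivially on $K$. But some such element lies in the inertia group at a prime dividing $D$. That prime does not divide $N\ell$, so the trace of this element is $2$.

 Theorem \ref{thm:criterion} now gives the contradiction.
\end{proof}

\appendix

\section{Subvarieties stable under Hecke correspondences}
\label{sect:appendix}

Here we prove the geometric statement used in Theorem \ref{thm:density}. The argument is modelled on \cite{Ed} and \cite{ER}. All varieties are over $\Fb$, with $\ell$ odd.

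\subsection{Monodromy}

We use two known results. The first is Igusa's theorem \cite{Ig}: for primes $q \ne \ell$, the Galois group of $\Fb(j)$ has image $\PSL_2(\FF_q)$ in the projective group of the $q$-torsion of an elliptic curve with invariant $j$. The second is Zarhin's theorem \cite{Za}: for abelian varieties $E, E'$ over a field $L_1$ finitely generated over $\FF_\ell$, the map
\[ \Hom_{L_1}(E, E') \otimes \FF_q \to \Hom_{\Gal(L_1^{\mathrm{sep}}/L_1)}(E[q], E'[q]) \]
is bijective for all but finitely many primes $q$.

\begin{lemma}
 \label{lemma:monodromy}
 Let $L$ be finitely generated over $\Fb$. Let $E_1, \dots, E_r$ be elliptic curves over $L$ with non-constant $j$-invariants, no two of which are geometrically isogenous. Then for all large primes $q$, the action on $q$-torsion gives a surjection $\Gal(L^{\mathrm{sep}}/L) \to \PSL_2(\FF_q)^r$.
\end{lemma}

\begin{proof}
 By Igusa's theorem, the image in each factor has index bounded independently of $q$. It is therefore the whole factor for large $q$, and the same holds over any fixed finite extension of $L$. The factors are non-abelian simple groups, so it suffices to prove surjectivity onto each pair of factors.

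 Choose a smooth variety $U$ with function field $L$ over which all the curves have good reduction. The group $H^1(U, \ZZ/2\ZZ)$ is finite, so all quadratic characters of $\pi_1(U)$ become trivial over one finite extension $L'$ of $L$. Write $L' = L_0\Fb$, where $L_0$ is finitely generated over $\FF_\ell$ and the curves are defined over $L_0$.

 Suppose that surjectivity fails for the pair $(a, b)$ and a large $q$. All automorphisms of $\PSL_2(\FF_q)$ are induced by $\GL_2(\FF_q)$. So by Goursat's lemma $E_b[q]$ is the twist of $E_a[q]$ by a character of $\pi_1(U)$ of order at most $2$. Over $L'$ the two modules are isomorphic and absolutely irreducible, so the homomorphisms between them form a line. The group $\Gal(L'/L_0)$ acts on this line by a character, whose square is trivial because both modules have cyclotomic determinant. Hence $E_a[q] \cong E_b[q]$ over the quadratic constant field extension $L_1$ of $L_0$. For large $q$ this contradicts Zarhin's theorem.
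\end{proof}

\subsection{Stable subvarieties}

For a prime $q \ne \ell$, let $\phi_q(X, Y)$ be the modular polynomial of level $q$. It is symmetric, and monic in each variable. For a closed subset $Z \subseteq \mathbb{A}^r$, put
\[ T_q Z = \{ y \in \mathbb{A}^r : \text{there is $z \in Z$ with $\phi_q(z_a, y_a) = 0$ for all $a$} \}. \]
This is closed, of the same dimension as $Z$.

\begin{theorem}
 \label{thm:heckestable}
 Let $Z \subseteq \mathbb{A}^r$ be closed, of positive dimension. Suppose that
 \begin{enumerate}[(i)]
  \item on each component of $Z$ of maximal dimension, the coordinates are non-constant, and are the $j$-invariants of elliptic curves over the function field no two of which are geometrically isogenous;
  \item $Z \subseteq T_q Z$ for infinitely many primes $q$.
 \end{enumerate}
 Then $Z = \mathbb{A}^r$.
\end{theorem}

\begin{proof}
 Choose $q$ as in (ii), so large that Lemma \ref{lemma:monodromy} applies to every component of maximal dimension. Let $Z_1$ be such a component. The equations $\phi_q(z_a, y_a) = 0$ define a finite flat cover of $Z_1$. The geometric points of its generic fibre are permuted transitively by the Galois group, because $\PSL_2(\FF_q)^r$ is transitive on $\mathbf{P}^1(\FF_q)^r$. So the cover is irreducible, and hence so is $T_q Z_1$.

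 By (ii), we have $Z_1 \subseteq T_q Z_2$ for some component $Z_2$, necessarily of maximal dimension. Irreducibility gives $Z_1 = T_q Z_2$. By symmetry of $\phi_q$ we then have $Z_2 \subseteq T_q Z_1$, and this is again an equality. Thus $T_q T_q Z_1 = Z_1$.

 Take a point $z \in Z_1$ whose coordinates are all ordinary. For each $n$, the variety $Z_1$ contains $T_q^{2n}\{z\}$, which is a product of $r$ finite subsets of $\mathbb{A}^1$. The sizes of these subsets tend to infinity with $n$, since an ordinary curve is $q$-power isogenous to curves whose endomorphism rings have arbitrarily large conductor. So the union of the sets $T_q^{2n}\{z\}$ is dense, and $Z_1 = \mathbb{A}^r$.
\end{proof}

\end{document}
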